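\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dimension-free pseudolocality]
{Existence of Ricci flows and pseudolocality with a universal isoperimetric constant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a complete manifold admits a complete Ricci flow if its scalar curvature is bounded below and its balls of some fixed radius satisfy the Euclidean isoperimetric inequality up to a factor $1-\delta$, where $0<\delta\leq 1/1600$. The flow satisfies $|Rm|\leq 20\sqrt{\delta}/t$ on an explicit time interval. Neither of these two constants depends on the dimension, and the power of $\delta$ is optimal. As applications we obtain Perelman's pseudolocality theorem and Anderson's gap theorem with universal smallness constants, and an explicit criterion for a manifold to be diffeomorphic to $\R^n$. The main tool is a dimension-free estimate of the curvature by the pointed Nash entropy.
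\end{abstract}

\maketitle

\section{Introduction}

The Ricci flow can be started from any closed manifold, by Hamilton \cite{Ham82}, and from any complete manifold of bounded curvature, by Shi \cite{Shi}. For complete metrics of unbounded curvature, existence is known in dimension two \cite{Top,GT}, and in higher dimensions under additional geometric hypotheses; see for instance \cite{CW,Hoch,He,Cheng}. This article is concerned with the hypotheses of Perelman's pseudolocality theorem. We ask how close to Euclidean the initial metric has to be, and find an answer that does not depend on the dimension.

All manifolds are connected and have dimension $n\geq2$. We write $S$ for the scalar curvature and $\omega_n$ for the volume of the Euclidean unit ball. Curvature is measured in the full tensor norm $|Rm|^2=\sum R_{ijkl}^2$, which dominates every sectional curvature. An open set satisfies the \emph{$\delta$-almost Euclidean isoperimetric inequality} if
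\[
Area(\partial\Omega)^n\geq(1-\delta)\,n^n\omega_n\,Vol(\Omega)^{n-1}
\]
for every smooth domain $\Omega$ compactly contained in it. The following theorem is due to Perelman \cite{Per}, and to Chau, Tam and Yu \cite{CTY} in the noncompact case.

\begin{thm}[Perelman's pseudolocality]\label{thm:perelman}
Given $n$ and $A>0$, there are $\delta_0(n,A)>0$ and $\epsilon_0(n,A)>0$ for which the following holds. Let $g(t)$, $0\leq t\leq T\leq(\epsilon_0r)^2$, be a complete Ricci flow with bounded curvature. If at time $0$ the ball $B_{g(0)}(x_0,r)$ has $S\geq-r^{-2}$ and satisfies the $\delta_0$-almost Euclidean isoperimetric inequality, then $|Rm|\leq A/t+(\epsilon_0r)^{-2}$ on $B_{g(t)}(x_0,\epsilon_0r)$ for $0<t\leq T$.
\end{thm}

F. He \cite[Theorem 1.2]{He} used this to construct a Ricci flow with $|Rm|\leq A/t+C$ from any complete metric with three properties: $S\geq-k$, the $\delta(n,A)$-almost Euclidean isoperimetric inequality in all balls of a fixed radius, and a quadratic lower bound for the Ricci curvature. Cheng \cite{Cheng} removed the Ricci hypothesis. Pseudolocality itself has been extended to local entropy hypotheses by Wang \cite{WangB}, derived from Nash entropy estimates in \cite{CMZ23,HeYan}, and freed from the bounded curvature assumption by Huang and Peng \cite{HP1,HP2}. In all these works the smallness constant comes from a compactness argument in a fixed dimension. Such an argument gives no value for it, and does not tell how it depends on $n$ or $A$.

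Our main theorem shows that one can take $\delta=\min\{A^2/400,\,1/1600\}$ in every dimension.

\begin{thm}\label{thm:main}
Let $0<\delta\leq1/1600$, $k\geq0$ and $0<r\leq\infty$. Let $(M^n,g)$ be a complete Riemannian manifold such that

(i) $S\geq-k$,

(ii) every geodesic ball of radius $r$ satisfies the $\delta$-almost Euclidean isoperimetric inequality.

\noindent Then there is a complete smooth Ricci flow $g(t)$ on $M$ with $g(0)=g$ and
\[
|Rm|(x,t)\leq\frac{20\sqrt\delta}{t}
\qquad\text{for}\quad
0<t\leq T:=\min\left\{\frac{r^2}{100\,(n+\log\delta^{-1})},\ \frac{\delta}{5k}\right\}.
\]
Moreover, $Vol_{g(t)}B_{g(t)}(x,\rho)\geq\kappa(n)\rho^n$ for $0<\rho\leq\sqrt t$, where $\kappa(n)>0$.
\end{thm}

When $r=\infty$ and $k=0$, this means that the flow exists for all time. The power $\sqrt\delta$ cannot be improved, even in that case (Proposition \ref{prop:sharp}). We do not claim that $1/1600$ is optimal. It cannot be replaced by $1/2$ (Remark \ref{rem:EH}).

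The proof of Theorem \ref{thm:main} does not use Theorem \ref{thm:perelman}. It rests on the following estimate in terms of the pointed Nash entropy $\N$, whose definition is recalled in Section 2.

\begin{thm}\label{thm:entropy}
Let $(M^n,g(t))$, $t\in[0,T]$, be a complete Ricci flow with bounded curvature, and let $0\leq\eta<1/1296$. If $\N_{x,t}(\tau)\geq-\eta$ for all $x\in M$ and $0<\tau<t\leq T$, then
\[
|Rm|\leq\frac{18\sqrt\eta}{t}\qquad\text{on }M\times(0,T].
\]
\end{thm}

The closest earlier results are the $\epsilon$-regularity theorems of Hein and Naber \cite{HN} and Bamler \cite{Bam}, which need the entropy to be small at only one point but have ineffective dimensional constants. We start from Bamler's formula \cite[Section 5]{Bam} relating $\N$ to the Fisher information of the heat kernel. Chow and Koirala \cite{CK} studied the deficit in this information, and constructed splitting maps from the heat kernel when it is small. We use maps of the same kind. We recover the curvature from their third derivatives by the Ricci identity, as is done for harmonic splitting maps in \cite{JN}. The new point is that these steps can be combined into an estimate of $|Rm|$ in which the dimension never appears.

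We give three applications. The first is a local version of the estimate in Theorem \ref{thm:main}. It shows that the constant $\delta_0$ of Theorem \ref{thm:perelman} is also independent of $n$.

\begin{cor}\label{cor:pseudo}
For each $n$ and $0<\delta\leq1/1600$ there is $\epsilon(n,\delta)>0$ with the following property. Let $(M^n,g(t))$, $t\in[0,T]$, be a complete Ricci flow with bounded curvature. Suppose that at time $0$ the ball $B_{g(0)}(x_0,r)$ has $S\geq-r^{-2}$ and satisfies the $\delta$-almost Euclidean isoperimetric inequality. Then $|Rm|\leq20\sqrt\delta/t$ on $B_{g(0)}(x_0,r/2)$ for $0<t\leq\min\{T,\epsilon r^2\}$.
\end{cor}

Gap theorems with ineffective dimensional constants were proved by Anderson \cite{And} for Ricci-flat manifolds, and by Yokota \cite{Yok} for ancient flows in terms of the reduced volume. We obtain gaps of universal size. When $Ric\geq0$, the asymptotic volume ratio is $AVR=\lim_{\rho\to\infty}Vol\,B(p,\rho)/(\omega_n\rho^n)$.

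\begin{cor}\label{cor:gap}
The following hold in every dimension.

(i) A complete ancient Ricci flow with bounded curvature on compact time intervals is flat if $\N_{x,t}(\tau)\geq-1/1299$ for all $x,t,\tau$.

(ii) A complete Ricci-flat manifold with $AVR\geq1-1/1300$ is isometric to $\R^n$.
\end{cor}

Cheeger and Colding \cite{CC} proved that a complete manifold with $Ric\geq0$ and $AVR\geq1-\delta(n)$ is diffeomorphic to $\R^n$. An isoperimetric version for $S\geq0$, again with an unspecified $\delta(n)$, appears in \cite{HP3}. We show that a constant of order $1/n$ suffices in both.

\begin{cor}\label{cor:diffeo}
Let $\delta_n=1/(400\max\{n,4\})$. A complete manifold $M^n$ with $S\geq0$ that satisfies the $\delta_n$-almost Euclidean isoperimetric inequality is diffeomorphic to $\R^n$. In particular, this holds if $Ric\geq0$ and $AVR\geq1-\delta_n$.
\end{cor}

In Section 2 we deduce Theorem \ref{thm:main} from Theorem \ref{thm:entropy}. The latter is proved in Section 3, and the corollaries in Section 4.

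\section{Proof of existence}

Call a complete Ricci flow on a compact time interval \emph{tame} if $Rm$ and each of its covariant derivatives are bounded. By Shi's estimates \cite{Shi}, a complete flow with bounded curvature is tame away from its initial time. It is tame up to that time if the initial metric has these bounds.

On a tame flow, let $K(x,t;y,s)$, $s<t$, be the fundamental solution of $\Box=\partial_t-\Delta_{g(t)}$. With $\tau=t-s$, write
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_{g(s)}=(4\pi\tau)^{-n/2}e^{-f}dV_{g(s)},
\qquad
\N_{x,t}(\tau)=\int f\,d\nu_{x,t;s}-\frac n2 .
\]
For an open set $U$, Perelman's entropy $\mu(U,g,\tau)$ is the infimum of
\[
\int\left(4\tau|\nabla\psi|^2+\tau S\psi^2-\psi^2\log\psi^2\right)dV-\frac n2\log(4\pi\tau)-n
\]
over $\psi\in C_c^\infty(U)$ with $\int\psi^2dV=1$. We need the following known facts.

\begin{lem}\label{lem:known}
On a tame flow, let $\nu=\nu_{x,t;s}$ and $\tau=t-s$. Unless indicated otherwise, geometric quantities refer to $g(s)$.

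(a) $\nu$ is a probability measure, and $\nu=\int\nu_{z,t';s}\,d\nu_{x,t;t'}(z)$ for $s<t'<t$. If $w$ is smooth and $w,\partial_tw,\nabla w,\nabla^2w$ are bounded, then $\frac{d}{ds}\int w\,d\nu_{x,t;s}=\int\Box w\,d\nu_{x,t;s}$. For each $\epsilon>0$ there is $C$, depending on $\epsilon$ and the flow, such that
\[
K(x,t;y,s)\leq\frac{C}{Vol\,B(x,1)}\,e^{-d(x,y)^2/C}\qquad\text{when }\tau\geq\epsilon .
\]

(b) $\N_{x,t}(\tau)$ is nonincreasing in $\tau$, and
\[
\mu(M,g(s),\tau)\leq\N_{x,t}(\tau)\leq0,\qquad \tau\int(|\nabla f|^2+S)\,d\nu\leq\frac n2 .
\]

(c) If $\int\varphi\,d\nu=0$, then $\int\varphi^2d\nu\leq2\tau\int|\nabla\varphi|^2d\nu$. For measurable sets $E,F$ we have $\nu(E)\nu(F)\leq\exp(-d(E,F)^2/8\tau)$.

(d) There is $z\in M$ with $\int d(z,\cdot)^2d\nu\leq\big(\frac{(n-1)\pi^2}{2}+4\big)\tau\leq5n\tau$.

(e) If $|S|\leq\rho^{-2}$ on $M\times[t-\rho^2,t]$, then $Vol_{g(t)}B_{g(t)}(x,\rho)\geq c(n)e^{\N_{x,t}(\rho^2)}\rho^n$.
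\end{lem}

Part (a) is standard; see \cite[Section 5]{CTY} for the Gaussian bound. Part (b) follows from Perelman's monotonicity formula; see \cite[Section 5]{Bam}. Part (c) is due to Hein and Naber \cite{HN}, and (d) and (e) to Bamler \cite[Proposition 3.12, Theorem 6.1]{Bam}. For the extension of these results of \cite{Bam} to complete flows with bounded curvature, see \cite[Appendix A]{Bam21} and \cite{CMZ21}.

The isoperimetric hypothesis enters in the usual way \cite{Per}. Suppose that $U$ satisfies the $\delta$-almost Euclidean isoperimetric inequality, $0\leq\delta<1$. Let $\psi\geq0$ be Lipschitz and compactly supported in $U$, with $\int\psi^2=1$. Its Schwarz symmetrization $\psi^*$ on $\R^n$ satisfies $\int|\nabla\psi^*|^2\leq(1-\delta)^{-2/n}\int|\nabla\psi|^2$. The Euclidean logarithmic Sobolev inequality therefore gives
\begin{equation}\label{eq:lsi}
\int\psi^2\log\psi^2+\frac n2\log(4\pi e)\leq\frac n2\log\left(\frac8n\int|\nabla\psi|^2\right)-\log(1-\delta).
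\end{equation}
If also $S\geq-k$ on $U$, then $\log a\leq a-1$, applied to $a=\frac{8\tau}{n}\int|\nabla\psi|^2$, yields
\begin{equation}\label{eq:mu}
\mu(U,g,\tau)\geq\log(1-\delta)-k\tau .
\end{equation}

We first bound the Nash entropy by inserting a truncated heat kernel into \eqref{eq:lsi}. Comparisons of this type appear in \cite{CMZ23,HeYan}. We need explicit errors, and we must allow a divergence term in the scalar curvature.

\begin{lem}\label{lem:nash}
Let $g(t)$, $t\in[0,T]$, be tame, and let $0<\delta\leq1/10$ and $k,\beta\geq0$. Suppose that at time $0$,

(i) $S\geq-k+\dv X$ for a smooth vector field $X$ with $|X|\leq\beta$,

(ii) every ball of radius $r$ satisfies the $\delta$-almost Euclidean isoperimetric inequality.

\noindent If $t\in(0,T]$ satisfies $100(n+\log\delta^{-1})t\leq r^2$, $kt\leq1$ and $\beta^2t\leq1$, then for all $x$,
\[
-\N_{x,t}(t)\leq\delta+7\delta^2+kt+\beta\sqrt{2nt}.
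\]
\end{lem}

\begin{proof}
Rescale so that $t=1$. We work in the metric $g(0)$ and write $\nu=\nu_{x,1;0}=K\,dV$, $\N=\N_{x,1}(1)$ and $J=\int|\nabla f|^2d\nu$. By Lemma \ref{lem:known}(b), $J$ is finite. Integrating by parts against cutoff functions that exhaust $M$, we get $\int S\,d\nu\geq-k-\beta\sqrt J$. Hence $J\leq\frac n2+k+\beta\sqrt J$, and
\begin{equation}\label{eq:J}
\sqrt J\leq\sqrt{n/2+k}+\beta\leq2\sqrt n .
\end{equation}

Put $\epsilon=\delta^4/n$ and $\rho=\sqrt{10n}+\sqrt{8\log(2/\epsilon)}$. The point $z$ of Lemma \ref{lem:known}(d) satisfies $\nu(B(z,\sqrt{10n}))\geq1/2$. Thus $\nu(M\setminus B(z,\rho))\leq\epsilon$ by Lemma \ref{lem:known}(c). Since $\log(2n)\leq n$,
\[
(\rho+1)^2\leq3\left(10n+8n+32\log\delta^{-1}+1\right)<r^2 .
\]
So $\chi=\min\{1,(\rho+1-d(z,\cdot))_+\}$ has compact support in $B(z,r)$. Set
\[
m=\int\chi^2d\nu\in[1-\epsilon,1],\qquad\psi=\chi\sqrt{K/m}.
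\]

We estimate both sides of \eqref{eq:lsi}. The mean of $f$ is $\bar f=\N+n/2$, and the Poincar\'e inequality gives
\[
\int\chi^2(f-\bar f)\,d\nu=\int(\chi^2-1)(f-\bar f)\,d\nu\leq\sqrt{2J\epsilon}\leq2\sqrt2\,\delta^2 .
\]
Also $\int\chi^2\log\chi^2\,d\nu\geq-\epsilon$, and $\epsilon\leq\delta^2/200$. Therefore
\begin{align*}
\int\psi^2\log\psi^2+\frac n2\log(4\pi e)
&=-\N-\log m+\frac1m\int\chi^2\left(\log\chi^2-(f-\bar f)\right)d\nu\\
&\geq-\N-3\delta^2 .
\end{align*}
Next, $2\nabla\psi=\sqrt{K/m}\,(2\nabla\chi-\chi\nabla f)$, so $4\int|\nabla\psi|^2\leq(\sqrt J+2\sqrt\epsilon)^2/m$. By \eqref{eq:J},
\begin{align*}
\frac n2\log\left(\frac8n\int|\nabla\psi|^2\right)
&\leq\frac n2\log\left(1+\frac{2k}n\right)+n\log\left(1+\frac{\beta+2\sqrt\epsilon}{\sqrt{n/2}}\right)-\frac n2\log m\\
&\leq k+\sqrt{2n}\,(\beta+2\sqrt\epsilon)+n\epsilon
\ \leq\ k+\beta\sqrt{2n}+3\delta^2 .
\end{align*}
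The lemma follows from \eqref{eq:lsi} and $-\log(1-\delta)\leq\delta+\delta^2$.
\end{proof}

Together with Theorem \ref{thm:entropy}, this controls the lifespan of Shi's solution.

\begin{lem}\label{lem:lifespan}
Let $(M,h)$ be complete, with $Rm$ and each of its covariant derivatives bounded. Suppose that $h$ satisfies (i) and (ii) of Lemma \ref{lem:nash}, and that $T>0$ satisfies
\[
100(n+\log\delta^{-1})T\leq r^2,\qquad\eta:=\delta+7\delta^2+kT+\beta\sqrt{2nT}<\frac1{1296}.
\]
Then there is a tame Ricci flow on $[0,T]$ starting from $h$, with $|Rm|\leq18\sqrt\eta/t$ and $\N_{x,t}(\tau)\geq-\eta$ for $0<\tau\leq t\leq T$.
\end{lem}

\begin{proof}
Let $[0,T^*)$ be the maximal interval of Shi's solution. On any $[0,T']$ with $T'<T^*$ and $T'\leq T$, the entropy bound follows from Lemmas \ref{lem:nash} and \ref{lem:known}(b). The curvature bound then follows from Theorem \ref{thm:entropy}. If $T^*\leq T$, the curvature would stay bounded as $t\to T^*$, contradicting maximality.
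\end{proof}

Next we approximate a noncompact manifold by conformal completions of bounded domains, following \cite{Top,Hoch,He}. In \cite{He} the Ricci hypothesis serves to bound the Laplacian of the conformal factor. Since Lemma \ref{lem:nash} tolerates a divergence, we only need to bound its gradient.

\begin{lem}\label{lem:conformal}
Let $(M,g)$ be complete and noncompact, satisfying (i) and (ii) of Theorem \ref{thm:main}, and let $p\in M$. For each integer $j\geq2$ there are a domain $U_j\supset B_g(p,j)$ and a complete metric $h_j\geq g$ on $U_j$ such that

(i) $h_j=g$ on $B_g(p,j)$, and the curvature of $h_j$ and each of its covariant derivatives are bounded,

(ii) $S_{h_j}\geq-k+\dv_{h_j}X_j$ with $|X_j|_{h_j}\leq2n/j$,

(iii) for finite $r'\leq r$, every $h_j$-ball of radius $r'$ satisfies the $\delta'$-almost Euclidean isoperimetric inequality, where $1-\delta'=(1-\delta)e^{-2n^2r'/j}$.
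\end{lem}

\begin{proof}
By smoothing the distance function, choose a smooth $\gamma$ with $|\nabla\gamma|\leq1$ and $0\leq\gamma-\frac12d_g(p,\cdot)\leq1$. Fix a smooth nonincreasing $\zeta:\R\to\R$ with $\zeta=1$ on $(-\infty,1]$, $\zeta>0$ on $(-\infty,3)$, $\zeta(3)=0$ and $|\zeta'|\leq1$. Let $U_j$ be the component of $\{\gamma<3j\}$ containing $p$, and define
\[
\phi=\zeta(\gamma/j),\qquad w=-\log\phi\geq0,\qquad h=h_j=e^{2w}g .
\]
Then $h=g$ on $B_g(p,j)$, and $|\nabla w|_h=|\nabla\phi|_g\leq1/j$. Since $w$ is proper on $U_j$, the metric $h$ is complete.

If $e_i$ is a $g$-orthonormal frame, then $\phi e_i$ is $h$-orthonormal. In these frames the connection of $h$ has the form $\phi\nabla+\nabla\phi\,*$, and its curvature has the form $\phi^2Rm_g+\phi\nabla^2\phi*g+\nabla\phi*\nabla\phi$. Hence every covariant derivative of $Rm_h$ is a polynomial in $\phi$, $Rm_g$ and their $g$-derivatives. These are bounded on the compact set $\overline{U_j}$, which proves (i).

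The conformal change formula, applied to $g=e^{-2w}h$, reads
\[
S_h=e^{-2w}S_g-2(n-1)\Delta_hw+(n-1)(n-2)|\nabla w|_h^2 .
\]
This gives (ii) with $X_j=-2(n-1)\nabla^hw$.

Finally, $B_h(y,r')\subset B_g(y,r)$, and $|w-w(y)|\leq r'/j$ on $B_h(y,r')$. For a domain in this ball, passing from $g$ to $h$ multiplies $Area^n/Vol^{n-1}$ by at least $e^{-2n(n-1)r'/j}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $M$ is noncompact, and take $(U_j,h_j)$ from Lemma \ref{lem:conformal}. Put
\[
r_j=\min\{r,\sqrt j\},\qquad1-\delta_j=(1-\delta)e^{-2n^2r_j/j},\qquad\beta_j=2n/j .
\]
Define $T_j$ by the formula for $T$ with $r_j$ in place of $r$. Then $T_j\leq j$ and $T_j\to T$, with $T_j=T$ for large $j$ if $T$ is finite. Since $\delta_j\geq\delta$, we have $100(n+\log\delta_j^{-1})T_j\leq r_j^2$. Moreover $\delta_j\to\delta$, $kT_j\leq\delta/5$, $7\delta<1/100$ and $\beta_j\sqrt{T_j}\to0$. So for large $j$,
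\[
\delta_j+7\delta_j^2+kT_j+\beta_j\sqrt{2nT_j}\leq1.21\,\delta<\frac1{1296}.
\]
Lemma \ref{lem:lifespan} gives tame flows $h_j(t)$ on $U_j\times[0,T_j]$ with
\begin{equation}\label{eq:approx}
|Rm|\leq\frac{19.8\sqrt\delta}{t}\leq\frac1{2t},\qquad\N\geq-1 .
\end{equation}
As $|S|\leq n|Rm|$, Lemma \ref{lem:known}(e) applies when $\rho^2\leq t/2n$. After decreasing the constant, we get the asserted volume bound for $h_j(t)$ and all $\rho\leq\sqrt t$. If $M$ is closed, the same argument with $h_j=g$ finishes the proof.

To take a limit we use Chen's estimate \cite[Corollary 3.2]{Chen}: if a complete flow has $|Rm|\leq a/t$, and $|Rm|\leq\rho^{-2}$ on $B(x,\rho)$ at time $0$, then $|Rm|(x,t)\leq C(n,a)\rho^{-2}$. Thus the curvature of $h_j(t)$ is bounded on each compact subset of $M$, uniformly in $t$ and in large $j$. Shi's local estimates with initial derivative bounds \cite[Theorem 14.16]{RF2} then bound all its derivatives on compact subsets of space-time, up to $t=0$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally smoothly to a Ricci flow $g(t)$ on $M$ with $g(0)=g$. The limit satisfies the curvature bound in \eqref{eq:approx}.

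By \eqref{eq:approx} and Perelman's distance estimate \cite[Lemma 8.3]{Per},
\[
d_{h_j(t)}\geq d_{h_j(0)}-C(n)\sqrt t\geq d_g-C(n)\sqrt t .
\]
Passing to the limit in the length of each curve gives $d_{g(t)}\geq d_g-C(n)\sqrt t$, so $g(t)$ is complete. The same inequality confines $B_{h_j(t)}(x,\rho)$ to a compact set independent of $j$. Hence the volume bound also passes to the limit.
\end{proof}

\section{Short-time analysis of the curvature}

We now prove Theorem \ref{thm:entropy}, using only Lemma \ref{lem:known} from the previous section. We compute in orthonormal frames, with $R_{ijij}$ the sectional curvature. Let $\nabla_t$ denote the time derivative in frames evolving by $\partial_te_i=Ric(e_i)$. In such frames the Ricci tensor drops out of the evolution equations that we need, and so their constants do not involve $n$.

\begin{lem}\label{lem:bochner}
Along a Ricci flow, $\Box|Rm|^2\leq8|Rm|^3$. If $\Box u=0$, then
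\begin{gather}
\nabla_t\,du=\Delta\,du,\qquad\Box|\nabla u|^2=-2|\nabla^2u|^2,\label{eq:grad}\\
\Box|\nabla^2u|^2\leq-2|\nabla^3u|^2+2\sqrt2\,|Rm|\,|\nabla^2u|^2,\label{eq:hess}\\
\sum_{i,j,k}\Big(\sum_lR_{ijkl}\nabla_lu\Big)^2\leq3|\nabla^3u|^2.\label{eq:ricci}
\end{gather}
\end{lem}

\begin{proof}
Consider the self-adjoint operator $(\mathcal Rh)_{ik}=R_{ijkl}h_{jl}$ on all $2$-tensors. Its Hilbert--Schmidt norm is $|Rm|$. We have
\[
\langle\mathcal Rh,h\rangle=\tfrac12R_{ijkl}(h_{ik}h_{jl}-h_{il}h_{jk}),\qquad
\sum(h_{ik}h_{jl}-h_{il}h_{jk})^2=2|h|^4-2|hh^T|^2 .
\]
So its operator norm is at most $|Rm|/\sqrt2$. Hamilton's evolution equation gives
\begin{align*}
\Box|Rm|^2&=-2|\nabla Rm|^2+2R_{ijkl}R_{ijpq}R_{klpq}+8R_{ijkl}R_{ipkq}R_{jplq}\\
&\leq2|Rm|^3+8\tr\mathcal R^3\leq(2+4\sqrt2)|Rm|^3\leq8|Rm|^3 .
\end{align*}
The identities \eqref{eq:grad} are Bochner's formula. The Hessian of $u$ solves the Lichnerowicz heat equation $(\nabla_t-\Delta)\nabla^2u=2\mathcal R(\nabla^2u)$; see \cite[Chapter 2]{CLN}. This gives \eqref{eq:hess}.

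For \eqref{eq:ricci}, let $H_{ijk}=\nabla_i\nabla_j\nabla_ku$, which is symmetric in $j,k$, and let $c=\sum H_{ijk}H_{jik}$. Then $0\leq\sum(H_{ijk}+H_{jki}+H_{kij})^2=3|H|^2+6c$. By the Ricci identity, the left side of \eqref{eq:ricci} equals $\sum(H_{ijk}-H_{jik})^2=2|H|^2-2c\leq3|H|^2$.
\end{proof}

For a tame flow on $[0,T]$, define the Fisher deficit (compare \cite{Bam,CK}) by
\[
D(x,t)=n-2t\int\frac{|\nabla_xK(x,t;y,0)|^2}{K(x,t;y,0)}\,dV_{g(0)}(y).
\]
The next lemma is the main step.

\begin{lem}\label{lem:key}
If a tame flow on $[0,T]$ satisfies $|Rm|\leq1/(2t)$, then
\[
\frac1t\int_0^ts^2\int|Rm|^2\,d\nu_{x,t;s}\,ds\leq3.85\,D(x,t)\qquad\text{on }M\times(0,T].
\]
\end{lem}

\begin{proof}
Rescale so that $t=1$, and write $[w]_s=\int w(\cdot,s)\,d\nu_{x,1;s}$ and $[w]_1=w(x,1)$. Identify $(T_xM,g(1))$ with $\R^n$. Let $u:M\times[0,1]\to\R^n$ be the bounded solution of $\Box u=0$ with arbitrary initial data in $C_c^\infty(M;\R^n)$. Since the flow is tame, each derivative of $u$ is bounded, so Lemma \ref{lem:known}(a) applies to the quantities below. Norms of $u$ and its derivatives include the sum over its $n$ components. Define
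\[
b(s)=\big[|\nabla u|^2\big]_s-2\tr du(x,1)+n,\qquad\bar b=\int_0^1b(s)\,ds .
\]

\emph{Step 1: $b$ controls the distance of $du$ from an isometry.}
Let $\sigma_1,\dots,\sigma_n$ be the singular values of $du$. We claim that
\begin{equation}\label{eq:sing}
\Big[\sum_l(\sigma_l-1)^2\Big]_s\leq b(s).
\end{equation}
For an $n\times n$ matrix $P$ and $\epsilon>0$, let $F(P)=\tr(PP^T+\epsilon^2I)^{1/2}$. This function is smooth. It is convex, being the trace norm of the block matrix $(P,\epsilon I)$. Take $P_{ai}=\nabla_iu^a$. Then $F(P)$ does not depend on the orthonormal frame, and \eqref{eq:grad} gives
\[
\Box F(P)=-\sum_iF''(P)(\nabla_iP,\nabla_iP)\leq0 .
\]
Hence $[F(P)]_s\geq[F(P)]_1$. Letting $\epsilon\to0$, we obtain
\[
\Big[\sum_l\sigma_l\Big]_s\geq\sum_l\sigma_l(x,1)\geq\tr du(x,1).
\]
Expanding the square now proves \eqref{eq:sing}. In particular $b\geq0$.

\emph{Step 2: $\bar b$ controls the third derivatives.}
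By \eqref{eq:grad}, \eqref{eq:hess} and $|Rm|\leq1/(2s)$,
\[
b'=-2\big[|\nabla^2u|^2\big]_s\leq0,\qquad b''\geq4\big[|\nabla^3u|^2\big]_s+\frac{\sqrt2}{s}\,b' .
\]
Integration by parts gives $-\int_0^1sb'\,ds=\bar b-b(1)\leq\bar b$, and then $\int_0^1s^2b''\,ds=b'(1)-2\int_0^1sb'\,ds\leq2\bar b$. Set $Z^a_{ijk}=R_{ijkl}\nabla_lu^a$. By \eqref{eq:ricci},
\begin{equation}\label{eq:Z}
\int_0^1s^2\big[|Z|^2\big]_s\,ds\leq3\int_0^1s^2\big[|\nabla^3u|^2\big]_s\,ds\leq\frac34(2+\sqrt2)\,\bar b .
\end{equation}

\emph{Step 3: $\bar b$ controls the curvature.}
At a given point, choose orthonormal bases of the tangent space and of $\R^n$ in which $du=\mathrm{diag}(\sigma_l)$. Put $\rho_l^2=\sum_{i,j,k}R_{ijkl}^2$. Then $|Rm|^2=\sum\rho_l^2$ and $|Z|^2=\sum\sigma_l^2\rho_l^2$. Antisymmetry in the last two indices gives $\rho_l^2\leq|Rm|^2/2$ for each $l$. By the triangle inequality,
\[
s|Rm|\leq s|Z|+s\Big(\sum_l(1-\sigma_l)^2\rho_l^2\Big)^{1/2}
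\leq s|Z|+\frac1{2\sqrt2}\Big(\sum_l(1-\sigma_l)^2\Big)^{1/2}.
\]
Take the norm in $L^2(d\nu_{x,1;s}\,ds)$, and use \eqref{eq:sing} and \eqref{eq:Z}. This gives
\begin{equation}\label{eq:Rmb}
\int_0^1s^2\big[|Rm|^2\big]_s\,ds\leq\left(\sqrt{\tfrac34(2+\sqrt2)}+\tfrac1{2\sqrt2}\right)^2\bar b\leq(1.96)^2\,\bar b\leq3.85\,\bar b .
\end{equation}

\emph{Step 4: the choice of $u$.}
Let $\xi(y)=\nabla_x\log K(x,1;y,0)\in\R^n$. Differentiating the representation formula for $u$ gives $\tr du(x,1)=[\langle u,\xi\rangle]_0$. Since $\Box|u|^2=-2|\nabla u|^2$, we also have $\int_0^1[|\nabla u|^2]_s\,ds\leq\frac12[|u|^2]_0$. Thus
\[
0\leq\bar b\leq\tfrac12\big[|u|^2\big]_0-2\big[\langle u,\xi\rangle\big]_0+n .
\]
This holds for all initial data in $C_c^\infty$, so $\xi\in L^2(\nu_{x,1;0})$ by duality. Let the initial data tend to $2\xi$ in this space. The right side tends to $n-2[|\xi|^2]_0=D(x,1)$, and the lemma follows from \eqref{eq:Rmb}.
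\end{proof}

\begin{prop}\label{prop:pointwise}
If a tame flow on $[0,T]$ satisfies $|Rm|\leq1/(2t)$, then
\[
t\,|Rm|(x,t)\leq18\sqrt{-\N_{x,t}(t)}\qquad\text{on }M\times(0,T].
\]
\end{prop}

\begin{proof}
Rescale so that the point is $(x,1)$, and keep the notation $[\,\cdot\,]_s$. Put $N(z,t)=\N_{z,t}(t)$. We first show that
\begin{equation}\label{eq:ND}
-N(x,1)\geq\int_0^1\frac{[D]_t}{2t}\,dt .
\end{equation}
This is an integrated form of Bamler's identity $\Box N=-D/2t$. We include the derivation because $M$ may be noncompact.

Fix $\epsilon\in(0,1)$. For each $y$, the function $v=K(\cdot,\cdot\,;y,0)$ is a positive solution of the heat equation on $M\times[\epsilon,1]$, bounded together with its derivatives. Apply Lemma \ref{lem:known}(a) to $(v+a)\log(v+a)$ and let $a\downarrow0$. We get
\begin{equation}\label{eq:vlogv}
(v\log v)(x,1)=[v\log v]_\epsilon-\int_\epsilon^1\big[|\nabla v|^2/v\big]_t\,dt .
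\end{equation}
The Gaussian bound and volume comparison for $g(0)$ give
\[
\int|K\log K|(z,\epsilon;y,0)\,dV_{g(0)}(y)\leq C\big(1+|\log Vol\,B(z,1)|\big)\leq C'\big(1+d(x,z)\big),
\]
with $C,C'$ independent of $z$. The right side is integrable against $\nu_{x,1;\epsilon}$, so we may integrate \eqref{eq:vlogv} in $y$ and use Fubini's theorem. Since $\int v\log v\,dV_{g(0)}(y)=-N-\frac n2\log(4\pi et)$, the result is
\[
-N(x,1)=-[N]_\epsilon+\int_\epsilon^1\frac{[D]_t}{2t}\,dt .
\]
Here $N\leq0$, and $D\geq0$ by Lemma \ref{lem:key}. Letting $\epsilon\to0$ proves \eqref{eq:ND}.

Now let $q(s)=[|Rm|^2]_s$. Integrating Lemma \ref{lem:key} against $\nu_{x,1;t}$ and using Lemma \ref{lem:known}(a), we find $t^{-1}\int_0^ts^2q\,ds\leq3.85\,[D]_t$. By Lemma \ref{lem:bochner} we have $q'\leq4q/s$, so $q(s)\geq s^4q(1)$. Therefore
\begin{align*}
-3.85\,N(x,1)&\geq\int_0^1\frac1{2t^2}\int_0^ts^2q(s)\,ds\,dt=\frac12\int_0^1s(1-s)q(s)\,ds\\
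&\geq\frac{q(1)}2\int_0^1s^5(1-s)\,ds=\frac{|Rm|^2(x,1)}{84}.
\end{align*}
Since $84\times3.85<18^2$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Fix $s\in(0,T)$. The flow is tame on $[s,T]$, so
\[
a(t)=\sup\{(t'-s)|Rm|(x,t'):x\in M,\ s\leq t'\leq t\}
\]
is continuous, and $a(s)=0$. Whenever $a(t)\leq1/2$, Proposition \ref{prop:pointwise} with initial time $s$ gives $a(t)\leq18\sqrt\eta<1/2$. Hence $a$ never reaches $1/2$, and $a(T)\leq18\sqrt\eta$. Now let $s\to0$.
\end{proof}

We end this section by showing that the square root in Theorem \ref{thm:main} is the correct power. If the initial metric has bounded curvature, then any complete flow with $|Rm|\leq C/t$ has bounded curvature, by Chen's estimate quoted in Section 2. It therefore coincides with Shi's solution \cite{CZ}, and it suffices to examine that solution.

\begin{prop}\label{prop:sharp}
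Let $n\geq4$. There are $c,t_0>0$ such that, for every small $\delta>0$, there is a complete metric of bounded curvature on $\R^n$ with the following properties. It has $S\geq0$, it satisfies the $\delta$-almost Euclidean isoperimetric inequality on all of $\R^n$, and Shi's solution has $t_0\sup|Rm|(\cdot,t_0)\geq c\sqrt\delta$.
\end{prop}

\begin{proof}
Take a constant algebraic Weyl tensor $W\neq0$ and a nonzero $\varphi\in C_c^\infty(\R^n)$. The tensor $h_{ik}=W_{ijkl}\partial_j\partial_l\varphi$ is symmetric, trace-free and divergence-free. Its Fourier transform shows that it is not zero. For small $\epsilon>0$ put
\[
P=I-\tfrac\epsilon2h,\qquad\hat g=(\det P)^{2/(n-1)}P^{-2}=I+\epsilon h+O(\epsilon^2).
\]
The volume density of $\hat g$ is $(\det P)^{1/(n-1)}$. Its area density on a hypersurface with Euclidean unit normal $\mathbf n$ is $|P\mathbf n|$. Since $P$ is positive, symmetric and divergence-free, Serre's inequality \cite{Serre}, applied to $\mathbf 1_\Omega P$, states that
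\[
\Big(\int_{\partial\Omega}|P\mathbf n|\Big)^n\geq n^n\omega_n\Big(\int_\Omega(\det P)^{1/(n-1)}\Big)^{n-1}.
\]
So $\hat g$ satisfies the exact Euclidean isoperimetric inequality.

The linearized scalar curvature $\partial_i\partial_jh_{ij}-\Delta\tr h$ vanishes. Thus $S_{\hat g}=O(\epsilon^2)$, and $\hat g$ is Euclidean outside the support of $h$. The function $v=(1+|x|^2)^{1-n/2}$ is strictly superharmonic on $\R^n$. Hence, for a large fixed $\Lambda$ and all small $\epsilon$, the metric $g=(1+\Lambda\epsilon^2v)^{4/(n-2)}\hat g$ has $S\geq0$. It satisfies the $\delta$-almost Euclidean isoperimetric inequality with $\delta=C\epsilon^2$.

The linearized Ricci tensor $-\frac12\Delta h$ is not identically zero, so $|Rm_g|(x_0)\geq c\epsilon$ at some point $x_0$. Initially $|\nabla^lRm|\leq C\epsilon$ for $l\leq2$. By the maximum principle these bounds persist on $[0,1]$ with a larger $C$. Thus $|\nabla_tRm|\leq C\epsilon$, and $|Rm|(x_0,t_0)\geq c\epsilon/2$ for some $t_0>0$ independent of $\epsilon$.
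\end{proof}

\section{Applications}

We begin with pseudolocality. The proof uses a blow-up argument, but this affects only the time $\epsilon(n,\delta)$, because Proposition \ref{prop:pointwise} supplies the estimate on the limit. We quote three results for complete flows with bounded curvature.

\begin{lem}\label{lem:local}
(a) \cite[Theorem 5.4]{WangA} Let $L\geq1000n$, and suppose that $Ric\leq(n-1)L/s$ on $B_{g(s)}(x,\sqrt s)$ for $0<s\leq t$. Then for $0<\tau<L^2t$,
\[
\mu\big(B_{g(t)}(x,8L\sqrt t),g(t),\tau\big)\geq\mu\big(B_{g(0)}(x,20L\sqrt t),g(0),\tau+t\big)-L^{-2}.
\]

(b) \cite[Theorem 3.3]{WangA} If a unit ball $B$ has $S\leq n$ and $\mu(B,g,\tau)\geq-1$ for $0<\tau\leq1$, then $Vol\,B\geq v(n)>0$.

(c) \cite{Lu} Given $v>0$ there is $\epsilon_1(n,v)\in(0,1/2)$ such that the following holds. If at time $s$ the ball $B_{g(s)}(x,1)$ has $|Rm|\leq1$ and volume at least $v$, then $|Rm|\leq\epsilon_1^{-2}$ on $B_{g(t)}(x,\epsilon_1)$ for $s\leq t\leq s+\epsilon_1^2$.
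\end{lem}

\begin{proof}[Proof of Corollary \ref{cor:pseudo}]
Take $r=1$ and put $A=20\sqrt\delta\leq1/2$. Let $\theta(x)\in(0,\infty]$ be the first time at which $t|Rm|(x,t)=A$. On each flow, $\theta$ has a positive lower bound. If the corollary fails, then for each $i\geq3$ there is a flow $g_i(t)$ satisfying the hypotheses, with $\theta\leq i^{-6}$ at some point of $B_{g_i(0)}(x_0,1/2)$.

Starting from that point, replace the current point $x$ by a point $y\in B_{g_i(0)}(x,i\sqrt{\theta(x)})$ with $\sqrt{\theta(y)}<(1-1/i)\sqrt{\theta(x)}$, as long as one exists. The process stops at some $x_i$. The radii of all the balls involved add up to at most $1/i$, so these balls lie in $B_{g_i(0)}(x_0,1)$.

Rescale so that $\theta(x_i)=1$, and put $t_i=(1-1/i)^2$. At time $0$, the ball $B_{g_i(0)}(x_i,i)$ has $S\geq-i^{-6}$ and satisfies the $\delta$-almost Euclidean isoperimetric inequality. Moreover,
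\[
|Rm|(x_i,1)=A,\qquad|Rm|\leq A/t\quad\text{on }B_{g_i(0)}(x_i,i)\times(0,t_i].
\]
By the shrinking balls lemma \cite[Corollary 3.3]{ST}, this ball contains $B_{g_i(t)}(x_i,i-C(n))$ for $t\leq t_i$. For large $i$, apply \eqref{eq:mu} and Lemma \ref{lem:local}(a) with $L=i/20$. For $0<t\leq t_i$ and $0<\tau<L^2t$ we obtain
\[
\mu\big(B_{g_i(t)}(x_i,8L\sqrt t),g_i(t),\tau\big)\geq\log(1-\delta)-i^{-6}(1+L^2)-L^{-2}.
\]
Lemma \ref{lem:local}(b) then gives $Vol_{g_i(t)}B_{g_i(t)}(x_i,1)\geq v(n)$ for $1/2\leq t\leq t_i$.

By Hamilton's compactness theorem \cite{Ham95}, a subsequence converges to a complete pointed flow $(M_\infty,g_\infty(t),x_\infty)$, $0<t<1$, with $|Rm|\leq A/t$. Transplanting compactly supported test functions shows that $\mu(M_\infty,g_\infty(t),\tau)\geq\log(1-\delta)$ for all $t$ and $\tau$. The limit is tame on each $[s,t]\subset(0,1)$. Apply Lemma \ref{lem:known}(b) and Proposition \ref{prop:pointwise} there, and let $s\to0$. This gives
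\[
t|Rm|(x_\infty,t)\leq18\sqrt{-\log(1-\delta)}\leq19\sqrt\delta\qquad\text{for }0<t<1 .
\]

Finally, apply Lemma \ref{lem:local}(c) to $g_i$ at time $1-\epsilon_1^2$, which lies in $[1/2,t_i]$ for large $i$. By Shi's local estimates, the functions $t\mapsto|Rm|(x_i,t)$ are uniformly Lipschitz on a fixed interval ending at $1$. For $t<1$ in this interval, letting $i\to\infty$ gives $20\sqrt\delta\leq19\sqrt\delta/t+C(n)(1-t)$. This is false for $t$ close to $1$.
\end{proof}

For the remaining applications we use Brendle's theorem \cite{Bre}: a complete noncompact manifold with $Ric\geq0$ satisfies the $\delta$-almost Euclidean isoperimetric inequality with $1-\delta=AVR$.

\begin{proof}[Proof of Corollary \ref{cor:gap}]
For (i), apply Theorem \ref{thm:entropy} with the initial time tending to $-\infty$.

For (ii), suppose first that the curvature is bounded. By Brendle's theorem, \eqref{eq:mu} and Lemma \ref{lem:known}(b), the static Ricci flow has $\N\geq\log(1-1/1300)\geq-1/1299$. It is flat by (i), and a complete flat manifold with $AVR>0$ is $\R^n$.

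If the curvature is unbounded, the usual point selection gives pointed rescalings of $M$ with $|Rm|=1$ at the base point and $|Rm|\leq4$ on balls whose radii tend to infinity. By the Bishop--Gromov theorem all volume ratios are at least $1-1/1300$. A subsequence therefore converges smoothly to a complete, nonflat, Ricci-flat manifold with bounded curvature and $AVR\geq1-1/1300$. This contradicts the first case.
\end{proof}

\begin{rem}\label{rem:EH}
For $n\geq4$, the product of the Eguchi--Hanson metric with $\R^{n-4}$ is Ricci-flat, has bounded nonzero curvature, and has $AVR=1/2$. It satisfies (i) and (ii) of Theorem \ref{thm:main} with $k=0$, $r=\infty$ and $\delta=1/2$. Its flow is static, so no bound $|Rm|\leq C/t$ holds for all time. Thus the best threshold for such a bound lies between $1/1600$ and $1/2$ in every dimension $n\geq4$.
\end{rem}

Our last proof uses the method of exhausting $M$ by geodesic balls of a long-time solution; see \cite{HeLee,WangB,HP4}.

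\begin{proof}[Proof of Corollary \ref{cor:diffeo}]
Theorem \ref{thm:main} gives a complete flow on $[0,\infty)$ with $|Rm|\leq20\sqrt{\delta_n}/t$. Its volume bound and \cite{CGT} show that the injectivity radius of $g(t)$ is greater than $c(n)\sqrt t$. For a unit vector $e_1$, each $R_{1j1j}^2$ occurs four times in $|Rm|^2$. Hence
\[
|Ric(e_1,e_1)|\leq\frac{\sqrt{n-1}}2|Rm|\leq\frac at,\qquad a=10\sqrt{(n-1)\delta_n}<\frac12 .
\]
It follows that $d_{g(t)}\leq t^ad_{g(1)}$ for $t\geq1$. So every compact set lies in $B_{g(t)}(p,c(n)\sqrt t)$ for large $t$, and this ball is diffeomorphic to $\R^n$. By the Brown--Stallings theorem (see \cite{Mil}), a manifold in which every compact set lies in an open set diffeomorphic to $\R^n$ is itself diffeomorphic to $\R^n$. The last assertion of the corollary follows from Brendle's theorem.
\end{proof}

\end{document}
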